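\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\one}{\mathbf 1}

\title[The Swiss cheese problem]{Uniqueness and limit shape in the Swiss cheese problem for the Wiener sausage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the variational problem
\[
\chi(u)=\inf\Big\{\|\nabla\psi\|_2^2:\ \|\psi\|_2=1,\ \int_{\R^d}\big(1-e^{-\psi^2}\big)\,dx\le u\Big\},\qquad d\ge2,
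\]
of van den Berg, Bolthausen and den Hollander. It gives the cost for a Wiener sausage to have at most a fraction $u\in(0,1)$ of its expected volume. Through a duality with the action ground state level of a scalar field equation, we determine all $u$ for which a minimizer exists, and we prove that it is unique up to sign and translation. The function $\chi$ is of class $C^1$, and it is analytic except at one point when $d\ge5$. We deduce a limit shape theorem for every $d\ge2$ and every $u\in(0,1)$: after rescaling and centering, the occupation measure of the conditioned path converges to $\psi^2$ and the density of the sausage to $1-e^{-\psi^2}$. This includes the regime in which a positive fraction of the time leaks to infinity. The variational results also apply to the intersection of two sausages.
\end{abstract}

\maketitle

\section{Introduction}

Let $\beta$ be a standard Brownian motion in $\R^d$, $d\ge2$, and let $W(t)$ be the closed $1$-neighborhood of $\beta[0,t]$, the Wiener sausage. Other radii are reduced to this one by scaling. Put $v_t=\kappa t$ if $d\ge3$, where $\kappa$ is the Newtonian capacity of the unit ball, and $v_t=2\pi t/\log t$ if $d=2$. Then
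\begin{equation}\label{LLN}
|W(t)|/v_t\to1\quad\text{in }L^2\text{ as }t\to\infty,
\end{equation}
see \cite{Sp,LG}. Van den Berg, Bolthausen and den Hollander \cite{BBH1} proved that, for $0<u<1$,
\begin{equation}\label{LDP}
\lim_{t\to\infty}\frac1\tau\log\PP\big(|W(t)|\le uv_t\big)=-\frac12\chi(u),\qquad\tau:=t\,v_t^{-2/d},
\end{equation}
where
\begin{equation}\label{chi}
\chi(u)=\inf\Big\{\|\nabla\psi\|_2^2:\ \psi\in H^1(\R^d),\ \|\psi\|_2=1,\ \int_{\R^d}\big(1-e^{-\psi^2}\big)\,dx\le u\Big\}.
\end{equation}
They interpreted \eqref{chi} as follows. On the scale $v_t^{1/d}$ the conditioned path has occupation density $\psi^2$, where $\psi$ is a minimizer, and the sausage leaves microscopic holes of density $e^{-\psi^2}$, like a Swiss cheese. This picture raises two questions, which were left open in \cite{BBH1}. Is the minimizer unique? Does the conditioned sausage really have this shape? We answer both for all $d\ge2$ and all $u\in(0,1)$.

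In the regime of much smaller volumes, studied by Donsker and Varadhan \cite{DV2}, the optimal shape is a ball by the Faber--Krahn inequality, and the corresponding confinement results are classical \cite{Sz,Bo,Po}. No explicit minimizer is available for \eqref{chi}. It is known from \cite{BBH1} that a minimizer exists for every $u$ if $d\le4$, whereas for $d\ge5$ existence fails near $u=1$ and $\chi$ follows a pure power law beyond a critical point. The range of the simple random walk is governed by the same function \cite{Ph}. The closest earlier work known to us is that of Erhard and Poisat \cite{EP}. For $d\ge3$ and deviations well below the mean, they proved the uniqueness of the minimizer and the convergence to it of the empirical measure of a skeleton of the conditioned walk. One difficulty is that \eqref{chi} has two Lagrange multipliers, which a priori may differ from one minimizer to another.

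We handle the multipliers with the method that Mederski and Zeng \cite{MZ} developed for normalized solutions of the Born--Infeld equation, building on Dovetta, Serra and Tilli \cite{DST}. One first solves the problem at a prescribed frequency $\mu$. One then identifies the one-sided derivatives of its least action $a(\mu)$ with the extreme masses of the ground states, and selects $\mu$ as an extremum of a function built from $a$. Finally, dilations give a duality formula, whose equality case identifies every constrained minimizer as an action ground state.

We treat a class of problems containing \eqref{chi}. Let $H\colon\R\to\R$ and $h=H'$ satisfy:
\begin{enumerate}[label={\rm(H\arabic*)}]
\item $H$ extends to an entire function, and $H(0)=h(0)=0<h'(0)$;
\item $h$ is positive and bounded on $(0,\infty)$;
\item $\sigma\mapsto\sigma h'(\sigma)/h(\sigma)$ is strictly decreasing on $(0,\infty)$.
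\end{enumerate}

\subsection{Variational framework}

For real-valued $\psi$ write
\[
T(\psi)=\|\nabla\psi\|_2^2,\qquad M(\psi)=\|\psi\|_2^2,\qquad A(\psi)=\int H(\psi^2)\,dx .
\]
Let $\bar m:=\sup_{\sigma>0}H(\sigma)/\sigma$ and $q:=(d-2)/d$. For $0<m<\bar m$ we study
\begin{equation}\label{em}
e(m):=\inf\big\{T(\psi):\ \psi\in H^1(\R^d),\ M(\psi)=1,\ A(\psi)\ge m\big\}.
\end{equation}
If $H(\sigma)=\sigma-1+e^{-\sigma}$, then $\bar m=1$ and $\chi(u)=e(1-u)$.

The prescribed frequency problem is
\begin{equation}\label{eq}
-\Delta Q=g_\mu(Q)\quad\text{in }\R^d,\qquad g_\mu(s):=\big(h(s^2)-\mu\big)s .
\end{equation}
The frequency ranges over $J:=(0,\bar m)$ if $d\le4$ and over $J:=[0,\bar m)$ if $d\ge5$. We work in $X_\mu:=H^1(\R^d)$ for $\mu>0$ and in $X_0:=D^{1,2}(\R^d)$. Put $U_\mu:=A-\mu M$, with $U_0:=A$. The action is $\frac12(T-U_\mu)$. On solutions, Poho\v zaev's identity $U_\mu=qT$ reduces it to $T/d$. Accordingly, the \emph{action ground state level} is
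\[
a(\mu):=\frac1d\inf\big\{T(\psi):\ \psi\in X_\mu\setminus\{0\},\ U_\mu(\psi)\ge qT(\psi)\big\}.
\]
A \emph{ground state} is a positive, radially decreasing solution $Q\in X_\mu$ of \eqref{eq} with
\begin{equation}\label{identities}
T(Q)=\int g_\mu(Q)Q\,dx=d\,a(\mu),\qquad U_\mu(Q)=(d-2)a(\mu).
\end{equation}
We show in Lemma \ref{extremals} and Theorem \ref{unique} that for each $\mu\in J$ there is exactly one ground state $Q_\mu$, and that $Q_\mu\in L^2(\R^d)$. We may therefore define
\[
c(\mu):=\frac{A(Q_\mu)}{M(Q_\mu)},\qquad
m_*:=\begin{cases}0,&d\le4,\\ c(0)>0,&d\ge5.\end{cases}
\]

\subsection{Main results}

For $d\ge3$ and $\mu\in J$ with $\mu<m$ set
\[
b_m(\mu):=d\,a(\mu)^{2/d}\Big(\frac{m-\mu}{d-2}\Big)^{q}.
\]

\begin{theorem}[minimizers]\label{main A}
Assume {\rm(H1)--(H3)} and $d\ge2$. The function $c$ is continuous and strictly increasing on $J$, and it maps $(0,\bar m)$ onto $(m_*,\bar m)$.
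\begin{enumerate}[label={\rm(\roman*)}]
\item If $m=c(\mu)$ with $\mu\in J$, then the minimizers of \eqref{em} are exactly the functions $\pm\psi_m(\cdot-x)$, $x\in\R^d$, where
\[
\psi_m:=Q_\mu\big(M(Q_\mu)^{1/d}\,\cdot\big).
\]
\item If $d\ge5$ and $0<m<m_*$, then \eqref{em} has no minimizer. The function $\psi_m:=\psi_{m_*}((m_*/m)^{1/d}\,\cdot)$ satisfies
\[
T(\psi_m)=e(m),\qquad A(\psi_m)=m,\qquad M(\psi_m)=m/m_*<1 .
\]
\item For every $m\in(0,\bar m)$ we have $e(m)=\max\{b_m(\mu):\mu\in J,\ \mu<m\}$ if $d\ge3$, and $e(m)=2a(m)$ if $d=2$.
\end{enumerate}
\end{theorem}

\begin{theorem}[rate function]\label{main B}
Assume {\rm(H1)--(H3)} and $d\ge2$.
\begin{enumerate}[label={\rm(\roman*)}]
\item $e$ is real analytic on $(m_*,\bar m)$, and $e'(c(\mu))=M(Q_\mu)^{2/d}$.
\item If $d\ge5$, then $e\in C^1(0,\bar m)$, but $e$ is not analytic at $m_*$.
\item If $h'>0$ on $(0,\infty)$, then $me'(m)/e(m)$ has a positive derivative on $(m_*,\bar m)$. If moreover $d=2$, then $e''>0$. In particular, $\chi$ is strictly convex in the plane.
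\end{enumerate}
\end{theorem}

We now return to the sausage. Its rescaled version and the rescaled occupation measure are
\[
S_t:=v_t^{-1/d}W(t),\qquad L_t:=\frac1t\int_0^t\delta_{v_t^{-1/d}\beta_s}\,ds .
\]
We call $\vp$ a \emph{test function} if it is $1$-Lipschitz and supported in some closed ball of radius $1$. For a signed measure $\nu$ let $\|\nu\|_*$ be the supremum of $|\int\vp\,d\nu|$ over all test functions. Functions are identified with the measures of which they are densities.

\begin{theorem}[limit shape]\label{main C}
Let $d\ge2$ and $0<u<1$, and let $\psi=\psi_{1-u}$ be given by Theorem \ref{main A} for $H(\sigma)=\sigma-1+e^{-\sigma}$. Under $\PP_t:=\PP(\,\cdot\mid|W(t)|\le uv_t)$,
\[
\inf_{x\in\R^d}\Big(\big\|L_t-\psi(\cdot-x)^2\big\|_*+\big\|\one_{S_t}-\big(1-e^{-\psi(\cdot-x)^2}\big)\big\|_*\Big)\longrightarrow0
\]
in probability as $t\to\infty$.
\end{theorem}

If $u\le1-m_*$, then $\psi^2$ is a probability density, and the centered occupation measure converges weakly to it. If $d\ge5$ and $u>1-m_*$, the path spends only the fraction $(1-u)/m_*$ of its time in the cheese. Since $\|\cdot\|_*$ is uniform over $\R^d$, the remaining time is spread out and forms no second lump. We do not determine the law of the center, nor the number of inflection points of $\chi$ for $d\ge3$.

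The proofs proceed as follows. Dilations turn $a(\mu)$ into the best constant of an inequality, which gives $e(m)\ge b_m(\mu)$. The formula $a'(\mu)=\frac12M(Q_\mu)$ yields
\begin{equation}\label{bprime}
\frac{b_m'(\mu)}{b_m(\mu)}=q\Big(\frac1{c(\mu)-\mu}-\frac1{m-\mu}\Big),
\end{equation}
so at a critical point of $b_m$ a dilate of $Q_\mu$ meets both constraints, and the bound is attained. In \cite{MZ} the frequency is a local minimum point, where the one-sided derivatives automatically agree. Here it is a maximum point, and a corner of $a$ has to be excluded separately. We do this by showing that the ground state is unique. The same inequality then controls all minimizing sequences. This is what we need for Theorem \ref{main C}, which we prove first on large tori, using the skeleton idea of \cite{BBH1}, and then in $\R^d$ by averaging over the size of the torus.

\begin{example}\rm
The function $H(\sigma)=\sigma-1+e^{-\sigma}$ satisfies (H1)--(H3), with $\sigma h'/h=\sigma/(e^\sigma-1)$. So does $H(\sigma)=(1-e^{-\sigma})^2$, with $\sigma h'/h=\sigma/(e^\sigma-1)-\sigma$. For the latter choice, \eqref{em} is the problem which governs large intersection volumes of two independent sausages \cite{BBH2}. Theorem \ref{main A} and Theorem \ref{main B}(i)--(ii) apply to it.
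\end{example}

Section \ref{sec action} is devoted to the level $a(\mu)$, and Section \ref{sec proofs} to the three theorems. The probabilistic estimates are collected in Appendix \ref{app torus}. Appendix \ref{app unique} contains the uniqueness and nondegeneracy of $Q_\mu$.

\smallskip
\noindent{\bf Notation.} $B_r(x)$ is the open ball, $B_r=B_r(0)$, $|E|$ is Lebesgue measure, and $\langle\cdot,\cdot\rangle$ is the $L^2$ product. Radial functions are also regarded as functions of $r=|x|$. When $\mu$ is fixed we write $g=g_\mu$ and $G(s)=H(s^2)-\mu s^2$, so that $G'=2g$.

\section{Action ground state level}\label{sec action}

The following is the analogue of the derivative formula of \cite{MZ}.

\begin{theorem}\label{derivative}
The map $\mu\mapsto Q_\mu$ is continuous from $(0,\bar m)$ to $H^1(\R^d)$. If $d\ge3$, then $a\in C^1(J)$ and $a'(\mu)=\frac12M(Q_\mu)$ on $J$.
\end{theorem}

We begin with preliminaries of Berestycki--Lions type \cite{BL,BGK}. By (H1)--(H2),
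\begin{equation}\label{growth}
0\le H(s^2)\le C\min\{s^2,s^4\},\qquad|h(s^2)s|\le C\min\{|s|,|s|^3\}.
\end{equation}
Fix $\mu\in J$. A function equal to a suitable constant on a large ball has $U_\mu>0$.

If $d\ge3$, then $H(s^2)\le\frac\mu2s^2+C_\mu|s|^{2^*}$ with $2^*=2d/(d-2)$. By Sobolev's inequality, the best constant $K(\mu)$ in
\begin{equation}\label{ineq3}
U_\mu(\psi)\le K(\mu)\,T(\psi)^{1/q},\qquad\psi\in X_\mu,
\end{equation}
is positive and finite. Both sides scale in the same way under $\psi\mapsto\psi(\cdot/\lambda)$. Dilating to $U_\mu=qT$, we find
\begin{equation}\label{K and a}
K(\mu)=q\,\big(d\,a(\mu)\big)^{-2/(d-2)},\qquad b_m(\mu)=\Big(\frac{m-\mu}{K(\mu)}\Big)^q .
\end{equation}
If $d=2$, the definition of $a$ reads
\begin{equation}\label{ineq2}
\psi\ne0,\quad U_\mu(\psi)\ge0\quad\Longrightarrow\quad T(\psi)\ge2a(\mu),
\end{equation}
and $a(\mu)>0$ because $A\le C\|\psi\|_4^4\le CMT$.

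We call $\psi\ne0$ a \emph{$\mu$-extremal} if equality holds in \eqref{ineq3}, or, for $d=2$, if $U_\mu(\psi)\ge0$ and $T(\psi)=2a(\mu)$. In the latter case $U_\mu(\psi)=0$, since otherwise $(1-\eps)\psi$ would violate \eqref{ineq2}. In every dimension, an extremal minimizes $T$ among the nonzero functions with the same value of $U_\mu$.

\begin{lemma}\label{compactness}
Let $\mu_n\to\mu$ in $J$, and let $\phi_n\in X_{\mu_n}$ be nonnegative and radially nonincreasing. Suppose that
\begin{itemize}
\item $T(\phi_n)=1$ and $U_{\mu_n}(\phi_n)\to K(\mu)$, if $d\ge3$;
\item $M(\phi_n)=1$, $U_{\mu_n}(\phi_n)\ge0$ and $\limsup T(\phi_n)\le2a(\mu)$, if $d=2$.
\end{itemize}
Then a subsequence converges in $X_\mu$ to a $\mu$-extremal.
\end{lemma}

\begin{proof}
If $d\ge3$ and $\mu>0$, then $\mu_nM(\phi_n)\le A(\phi_n)\le\frac\mu2M(\phi_n)+C$ for large $n$. So in all cases $(\phi_n)$ is bounded in $X_\mu$. Along a subsequence it converges weakly and in $L^2_{\rm loc}$ to some $\phi$. By monotonicity, $\phi_n\le C|x|^{-d/2}$ if $\mu>0$, and $\phi_n\le C|x|^{-(d-2)/2}$ if $\mu=0$, in which case $d\ge5$. The fourth power of either bound is integrable at infinity, so $A(\phi_n)\to A(\phi)$ by \eqref{growth}.

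For $d\ge3$ we get $U_\mu(\phi)\ge K(\mu)$ and $T(\phi)\le1$. By \eqref{ineq3} both are equalities. For $d=2$ we get $A(\phi)\ge\mu\ge\mu M(\phi)$ and $T(\phi)\le2a(\mu)$. Hence $\phi$ is an extremal, $U_\mu(\phi)=0$ and $M(\phi)=1$. In both cases $T(\phi_n)\to T(\phi)$, and $M(\phi_n)\to M(\phi)$ if $\mu>0$, so the convergence is strong.
\end{proof}

\begin{lemma}\label{extremals}
For $\mu\in J$ a ground state exists. The $\mu$-extremals are exactly the functions $\pm Q(\lambda(\cdot-x))$, where $Q$ is a ground state, $\lambda>0$ and $x\in\R^d$. Every ground state is smooth, belongs to $L^2(\R^d)$, and satisfies $Q'(r)<0$ for $r>0$.
\end{lemma}

\begin{proof}
Schwarz rearrangement and Lemma \ref{compactness} give a nonnegative, radially nonincreasing extremal. Let $\phi$ be any such extremal. Since $g(\phi)\not\equiv0$, we have $-\Delta\phi=\lambda g(\phi)$ for some $\lambda\ne0$. For $d\ge3$, differentiating the quotient in \eqref{ineq3} gives $\lambda=qT(\phi)/U_\mu(\phi)>0$. For $d=2$, $\lambda<0$ would imply $\langle g(\phi),\phi\rangle<0$, and $(1-\eps)\phi$ would violate \eqref{ineq2}. Thus $Q=\phi(\cdot/\sqrt\lambda)$ solves \eqref{eq} and satisfies \eqref{identities}. Conversely, \eqref{identities} shows that every ground state is an extremal.

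By \eqref{growth} and elliptic regularity, $Q$ is smooth and bounded, and $Q>0$ by the strong maximum principle. If $Q'(r_0)=0$ with $r_0>0$, then $Q''(r_0)=0$ since $Q'\le0$. Then $g(Q(r_0))=0$, and $Q$ is constant by ODE uniqueness, which is absurd.

Now let $\psi$ be an arbitrary extremal. Its rearrangement $|\psi|^*$ is an extremal with the same $T$, and we have just seen that $\nabla|\psi|^*\ne0$ away from the origin. The theorem of Brothers and Ziemer \cite{BZ,BF} states that in this situation $|\psi|$ is a translate of $|\psi|^*$. As $|\psi|$ is continuous and positive, $\psi$ has constant sign.

It remains to show that $Q\in L^2$ when $\mu=0$. We have $Q\le Cr^{-\gamma}$ for $\gamma=(d-2)/2>1$. Any such bound, inserted in $-r^{d-1}Q'(r)\le C\int_0^rs^{d-1}Q^3\,ds$, improves to every exponent below $\min\{d-2,3\gamma-2\}$. By iteration it holds for every $\gamma<d-2$, and $d-2>d/2$.
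\end{proof}

For $\mu>0$ and small $\eps>0$, the usual comparison with exponentials gives
\begin{equation}\label{decay}
Q\ge C_\eps^{-1}e^{-(\sqrt\mu+\eps)r},\qquad Q+|Q'|+|Q''|\le C_\eps e^{-(\sqrt\mu-\eps)r}.
\end{equation}
From now on we use Theorem \ref{unique}, whose proof relies only on Lemma \ref{extremals} and the facts preceding it.

\begin{proof}[Proof of Theorem \ref{derivative}]
Let $\phi_\mu$ be the dilate of $Q_\mu$ with $T=1$ if $d\ge3$, and with $M=1$ if $d=2$. For $d\ge3$ and $\mu<\nu$ in $J$, testing \eqref{ineq3} at each frequency with the extremal of the other gives
\begin{equation}\label{comparison}
M(\phi_\nu)\le\frac{K(\mu)-K(\nu)}{\nu-\mu}\le M(\phi_\mu).
\end{equation}
In particular $K$ is continuous on $J$. For $d=2$ we have $U_\mu((1+\eps)Q_\mu)>0$ for small $\eps>0$ by \eqref{identities}, so $a$ is upper semicontinuous. In both cases Lemma \ref{compactness} applies to $\phi_{\mu_n}$ whenever $\mu_n\to\mu$, and uniqueness gives $\phi_{\mu_n}\to\phi_\mu$ in $X_\mu$. For $\mu>0$ the multiplier $T(\phi_\mu)/\langle g_\mu(\phi_\mu),\phi_\mu\rangle$ is then continuous, and hence so is $Q_\mu$.

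Let $d\ge3$. The function $M(\phi_\mu)$ is continuous on $J$; at $\mu=0$ this follows from \eqref{comparison} and Fatou's lemma. So \eqref{comparison} gives $K\in C^1(J)$ and
\begin{equation}\label{Kprime}
K'(\mu)=-M(\phi_\mu),\qquad-\frac{K'(\mu)}{K(\mu)}=\frac{M(Q_\mu)}{U_\mu(Q_\mu)}=\frac1{c(\mu)-\mu}.
\end{equation}
By \eqref{K and a} and \eqref{identities}, this is the asserted formula. It also proves \eqref{bprime}.
\end{proof}

For $\mu\in(0,\bar m)$ and $Q=Q_\mu$ put $\cL:=-\Delta-g'(Q)$ and $y:=-x\cdot\nabla Q$. Then
\begin{equation}\label{L}
\cL y=-2g(Q),\qquad\cL Q=g(Q)-Qg'(Q)=-2Q^3h'(Q^2).
\end{equation}
The second order condition for the constrained minimum reads
\begin{equation}\label{second order}
\langle v,\cL v\rangle\ge0\quad\text{whenever }v\in H^1(\R^d)\text{ and }\langle v,g(Q)\rangle=0 .
\end{equation}

\begin{lemma}\label{analytic}
The map $\mu\mapsto Q_\mu\in H^2(\R^d)\cap L^\infty(\R^d)$ is real analytic on $(0,\bar m)$. Its derivative $w$ solves $\cL w=-Q_\mu$, and $a'(\mu)=\frac12M(Q_\mu)$ also for $d=2$.
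\end{lemma}

\begin{proof}
Let $Y$ be the Banach algebra of radial functions in $L^2\cap C_0$. The map $(\mu,v)\mapsto v-(-\Delta+\mu)^{-1}(h(v^2)v)$ is analytic with values in $Y$. Its $v$-derivative at $Q_\mu$ is a compact perturbation of the identity, and it is injective by Theorem \ref{nondegenerate}. By \eqref{growth} and elliptic estimates, $Q_\mu$ is bounded in $C^1$, locally uniformly in $\mu$. Hence $\mu\mapsto Q_\mu$ is continuous into $Y$ by Theorem \ref{derivative}, and it coincides locally with the analytic branch given by the implicit function theorem. The remaining assertions follow from \eqref{eq} and by differentiating $a=\frac12(T-U_\mu)(Q_\mu)$.
\end{proof}

\section{Proofs of the main results}\label{sec proofs}

\subsection{Behavior of $c(\mu)$}

For $d=2$, \eqref{identities} gives $c(\mu)=\mu$.

\begin{lemma}\label{behavior}
Let $d\ge3$. Then $c$ is continuous on $J$, $\mu<c(\mu)<\bar m$, and $c'>0$ on $(0,\bar m)$. If $d\le4$, then $c(\mu)\to0$ as $\mu\to0^+$.
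\end{lemma}

\begin{proof}
Continuity and $c(\mu)>\mu$ follow from \eqref{Kprime}. Since $H(\sigma)<\bar m\sigma$ for small $\sigma>0$, we have $c<\bar m$.

Let $\mu>0$. Write $M$ and $U$ for $M(Q_\mu)$ and $U_\mu(Q_\mu)$, and use a dot for $d/d\mu$. From $c=\mu+U/M$ and $\dot U=(d-2)M/2$ we obtain
\begin{equation}\label{cprime}
\dot c=\frac d2-\frac{U\dot M}{M^2}.
\end{equation}
Integration by parts and \eqref{L} give
\[
\langle y,Q\rangle=\tfrac d2M,\qquad\langle y,g(Q)\rangle=\tfrac d2U,\qquad\langle w,g(Q)\rangle=-\tfrac12\langle\cL w,y\rangle=\tfrac d4M .
\]
Hence $z:=w-\frac M{2U}y$ is orthogonal to $g(Q)$, and $\cL z=-Q+\frac MUg(Q)$. Therefore
\[
\langle z,\cL z\rangle=-\langle z,Q\rangle=-\frac{\dot M}2+\frac{dM^2}{4U}=\frac{M^2}{2U}\,\dot c .
\]
By \eqref{second order}, $\dot c\ge0$. Equality would force $\cL z\in\R g(Q)$, hence $Q\in\R g(Q)$. This is impossible because $h(Q^2)$ is not constant.

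Finally let $d\le4$ and suppose that $c(0^+)>0$. By \eqref{Kprime}, $-K'/K$ is bounded near $0$. So $K_0:=K(0^+)$ is finite, and $\phi_\mu$ stays bounded in $H^1$. Note that $K_0$ is the supremum of $A/T^{1/q}$ on $H^1\setminus\{0\}$. As in Lemma \ref{compactness}, a weak limit $\phi\ge0$ of $\phi_\mu$ satisfies $A(\phi)\ge K_0$ and $T(\phi)\le1$, so it attains this supremum. Then $-\Delta\phi=\lambda h(\phi^2)\phi\ge0$ with $\lambda>0$. A nontrivial nonnegative superharmonic function is bounded below by a multiple of $|x|^{2-d}$ at infinity. For $d\le4$ this contradicts $\phi\in L^2$.
\end{proof}

\subsection{Proofs of Theorems \ref{main A} and \ref{main B}}

\begin{proof}[Proof of Theorem \ref{main A}]
The properties of $c$ follow from Lemma \ref{behavior}, and they are trivial for $d=2$. If $m=c(\mu)$, then $\psi_m$ is a $\mu$-extremal with $M=1$ and $A=m$.

Let $\psi$ be admissible in \eqref{em}. If $d=2$, then $U_m(\psi)\ge0$, so $T(\psi)\ge2a(m)$, with equality exactly when $\psi$ is an $m$-extremal. If $d\ge3$, then for every $\mu\in J$ with $\mu<m$,
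\[
K(\mu)T(\psi)^{1/q}\ge U_\mu(\psi)\ge m-\mu .
\]
Thus $T(\psi)\ge b_m(\mu)$, with equality exactly when $\psi$ is a $\mu$-extremal with $A(\psi)=m$.

If $m=c(\mu)$, these bounds are attained by $\psi_m$. Hence every minimizer is a $\mu$-extremal with $M=1$. By Lemma \ref{extremals} and Theorem \ref{unique}, it equals $\pm\psi_m(\cdot-x)$. This proves (i), and (iii) in this range.

Let $d\ge5$ and $m<m_*$. Then $\psi_m$ is a $0$-extremal with $A=m$ and $M=m/m_*$, so $T(\psi_m)=b_m(0)\le e(m)$. Choose $\eta\in C_c^\infty$ with $M(\eta)=1-m/m_*$. The function $(\psi_m^2+\lambda^{-d}\eta(\cdot/\lambda)^2)^{1/2}$ is admissible because $H$ is increasing. Its Dirichlet integral is at most $T(\psi_m)+\lambda^{-2}T(\eta)$. Letting $\lambda\to\infty$ gives $e(m)=b_m(0)$. A minimizer would be a $0$-extremal with $A=m$, and would therefore have $M=m/m_*<1$. This proves (ii) and completes (iii).
\end{proof}

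\begin{proof}[Proof of Theorem \ref{main B}]
We write $T$, $M$, $A$ for the values at $Q=Q_\mu$.

(i) We have $e(c(\mu))=T(\psi_{c(\mu)})=d\,a(\mu)M^{-q}$. This is analytic in $\mu$ by Lemma \ref{analytic}, and $c$ has an analytic inverse by Lemma \ref{behavior}. By \eqref{cprime}, which is trivially true for $d=2$, the $\mu$-derivative of $d\,aM^{-q}$ equals $M^{2/d}\dot c$.

(ii) For $m\le m_*$ we have $e(m)=(m/K(0))^q$. Since $A(Q_0)=qT(Q_0)$, the left derivative at $m_*$ is $qe(m_*)/m_*=M(Q_0)^{2/d}$. By (i) and Theorem \ref{derivative}, this is also the limit of $e'$ from the right. For $m>m_*$ the minimizer is not a $0$-extremal, so $e(m)>(m/K(0))^q$. Hence $e$ is not analytic at $m_*$.

(iii) By (i), $me'(m)/e(m)=A/T$ at $m=c(\mu)$. Put $z:=w-\frac M{2T}y$. Since $\langle y,Qh(Q^2)\rangle=\frac d2A$ and $\dot T=\frac d2M$,
\begin{equation}\label{goal}
2\langle z,Qh(Q^2)\rangle=\dot A-A\,\dot T/T .
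\end{equation}
We must show that this is positive. By \eqref{L} and \eqref{identities},
\[
\cL z=\frac MT\,Q\big(h(Q^2)-\bar h\big),\qquad\bar h:=\frac1M\int h(Q^2)Q^2\,dx .
\]
Let $\zeta:=z/Q$ and $p:=-Q\cL Q=2Q^4h'(Q^2)>0$. Then $\int p\zeta\,dx=-\langle\cL z,Q\rangle=0$. Write $\zeta=\xi_+-\xi_-$, where $\xi_\pm$ are radial, $\xi_\pm'=\max\{\pm\zeta',0\}$ and $\int p\,\xi_\pm\,dx=0$. The functions $w$ and $w'$ obey the upper bound in \eqref{decay}, by the same comparison argument. So $\zeta'=O(e^{\eps r})$ for every $\eps>0$, and $Q\xi_\pm\in H^1$. For such functions,
\[
\langle Q\xi,\cL(Q\tilde\xi)\rangle=\int Q^2\nabla\xi\cdot\nabla\tilde\xi\,dx-\int p\,\xi\tilde\xi\,dx .
\]
We have $\langle Q,\cL Q\rangle<0$ and $\langle Q\xi_+,\cL Q\rangle=0$. By \eqref{second order}, $\cL$ is not negative definite on any plane, so $\langle Q\xi_+,\cL(Q\xi_+)\rangle\ge0$. Both $\xi_\pm$ are nondecreasing, and Chebyshev's correlation inequality gives
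\[
\langle\cL z,Q\xi_+\rangle=\langle Q\xi_+,\cL(Q\xi_+)\rangle+\int p\,\xi_+\xi_-\,dx\ge0 .
\]
On the other hand, $h(Q^2)$ is strictly decreasing in $r$. The same inequality, now with the weight $Q^2$, gives $\langle\cL z,Q\xi_+\rangle<0$ unless $\xi_+$ is constant. Thus $\zeta$ is nonincreasing. It has $p$-mean zero and does not vanish identically, since $\cL z\ne0$. By (H3), $Q^2h(Q^2)/p$ is strictly decreasing in $r$. Consequently
\[
\langle z,Qh(Q^2)\rangle=\int p\,\zeta\,\frac{Q^2h(Q^2)}p\,dx>0 .
\]
By \eqref{goal}, $\theta(m):=me'(m)/e(m)$ has a positive derivative.

By (H1) and (H3), $\sigma h'<h$, and hence $\sigma h<2H$. For $d=2$ we have $\mu M=A$, so $T=\int(Q^2h(Q^2)-H(Q^2))\,dx<A$ and $\theta>1$. Then $m^2e''/e=\theta^2-\theta+m\theta'>0$.
\end{proof}

We also need the following description of minimizing sequences.

\begin{lemma}\label{stability}
Let $0<m<\bar m$ and $2<s<\min\{4,2^*\}$, where $2^*=\infty$ for $d=2$. Let $\phi_n\in H^1(\R^d)$ be nonnegative, with
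\[
M(\phi_n)\le1,\qquad\liminf A(\phi_n)\ge m,\qquad\limsup T(\phi_n)\le e(m).
\]
Then, along a subsequence, $A(\phi_n)\to m$ and $\|\phi_n-\psi_m(\cdot-x_n)\|_s\to0$ for suitable $x_n\in\R^d$.
\end{lemma}

\begin{proof}
Since $A\le C\|\cdot\|_s^s$, Lions' vanishing lemma \cite{Li} shows that, after translations and along a subsequence, $\phi_n\to\phi\ne0$ weakly in $H^1$ and a.e. Put $r_n=\phi_n-\phi$. By the Brezis--Lieb lemma \cite{BrL}, each of $T$, $M$, $A$ at $\phi_n$ equals the sum of its values at $\phi$ and $r_n$, up to $o(1)$. We may assume that all these quantities converge. Let $T_\infty=\lim T(r_n)$, so that $T(\phi)+T_\infty\le e(m)$.

Let $\mu=c^{-1}(m)$ if $m>m_*$, and $\mu=0$ otherwise. Then $\lim U_\mu(\phi_n)\ge m-\mu$. If $d\ge3$, then $m-\mu=K(\mu)e(m)^{1/q}$, and \eqref{ineq3} gives
\[
\big(T(\phi)+T_\infty\big)^{1/q}\le e(m)^{1/q}\le\frac{U_\mu(\phi)}{K(\mu)}+T_\infty^{1/q}\le T(\phi)^{1/q}+T_\infty^{1/q}.
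\]
As $1/q>1$ and $T(\phi)>0$, we get $T_\infty=0$, and $\phi$ is a $\mu$-extremal with $T(\phi)=e(m)$. So $\phi$ is a translate of $\psi_m$.

If $d=2$ and $U_m(\phi)<0$, then $U_m(r_n)>0$ for large $n$. By \eqref{ineq2} this gives $T_\infty\ge e(m)$, which is impossible. Thus $U_m(\phi)\ge0$, and again $T_\infty=0$ and $\phi$ is an extremal.

In all cases $r_n\to0$ in $L^s$ by the Gagliardo--Nirenberg inequality, so $A(\phi_n)\to A(\phi)$. For $d=2$ this gives $m\le A(\phi)=mM(\phi)$. Hence $M(\phi)=1$, and $\phi$ is a translate of $\psi_m$ in this case too.
\end{proof}

\subsection{Proof of Theorem \ref{main C}}

Now $H(\sigma)=\sigma-1+e^{-\sigma}$, $m=1-u$ and $\psi=\psi_m$. By Brownian scaling, $L_t$ is the normalized occupation measure of a standard Brownian motion $X$ on $[0,\tau]$, and $S_t$ is the closed $\rho$-neighborhood of $X[0,\tau]$, with $\rho=v_t^{-1/d}$.

For $\Lambda>2$ let $\T=\R^d/\Lambda\Z^d$, and let $L_t^\Lambda$ and $S_t^\Lambda$ be the projections of $L_t$ and $S_t$ to $\T$. The pair $(L_t^\Lambda,\one_{S_t^\Lambda})$ takes values in the set of pairs $(\nu,\omega)$, where $\nu$ is a probability measure on $\T$ and $0\le\omega\le1$. This set is compact and metrizable for the weak topology. Let $\cZ_\Lambda$ consist of the pairs $(\phi^2,\omega)$ such that
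\[
0\le\phi\in H^1(\T),\quad M(\phi)=1,\quad T(\phi)\le\chi(u),\quad1-e^{-\phi^2}\le\omega\le1,\quad\int_\T\omega\,dx\le u .
\]

\begin{lemma}\label{limit points}
Every limit point, as $t\to\infty$, of the laws of $(L_t^\Lambda,\one_{S_t^\Lambda})$ under $\PP_t$ is concentrated on $\cZ_\Lambda$.
\end{lemma}

\begin{proof}
By Donsker and Varadhan \cite{DV1}, $L_t^\Lambda$ satisfies a large deviation principle with speed $\tau$. The rate function is lower semicontinuous; it equals $\frac12T(\phi)$ at $\nu=\phi^2$ with $0\le\phi\in H^1(\T)$, and $+\infty$ elsewhere. On the complement of any open neighborhood of the compact set $\{\phi^2:T(\phi)\le\chi(u)\}$, its minimum exceeds $\frac12\chi(u)$. By \eqref{LDP}, this complement has $\PP_t$-probability $o(1)$. So, under a limit law, $\nu=\phi^2$ with $T(\phi)\le\chi(u)$. The inequality $\int\omega\le u$ also passes to the limit.

Apply Lemma \ref{covering} with $\Gamma>\frac12\chi(u)$. The inequality \eqref{cover} is a closed condition on the pair, and it holds with $\PP_t$-probability $1-o(1)$. So it holds almost surely under the limit law. By \eqref{Legendre}, it implies
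\[
\int\vp\,\omega\,dx\ge\int\vp\,(1-e^{-\phi^2})\,dx-\delta .
\]
Letting $\vp$ run through a countable dense set and $\delta\to0$, we get $\omega\ge1-e^{-\phi^2}$.
\end{proof}

For $x\in\T$ let $\psi_x(z):=\psi(\operatorname{dist}_\T(z,x))$. Define $\|\cdot\|_*$ on $\T$ as on $\R^d$, and put
\[
D_\Lambda(\nu,\omega):=\min_{x\in\T}\Big(\|\nu-\psi_x^2\|_*+\big\|\omega-(1-e^{-\psi_x^2})\big\|_*\Big).
\]
This is a weakly continuous function of the pair.

\begin{lemma}\label{torus shape}
For every $\delta>0$ there is $\Lambda(\delta)$ such that, for each $\Lambda\ge\Lambda(\delta)$,
\[
\PP_t\big(D_\Lambda(L_t^\Lambda,\one_{S_t^\Lambda})\ge\delta\big)\to0\quad\text{as }t\to\infty .
\]
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{limit points} gives $\Lambda_n\to\infty$ and $(\phi_n^2,\omega_n)\in\cZ_{\Lambda_n}$ with $D_{\Lambda_n}(\phi_n^2,\omega_n)\ge\delta$. Note that $A(\phi_n)=1-\int(1-e^{-\phi_n^2})\ge m$.

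By averaging over shifts, choose a fundamental cube $C_n$ whose inner boundary layer of width $\Lambda_n^{1/2}$ carries at most $2d\Lambda_n^{-1/2}$ of the mass of $\phi_n^2$. Multiply $\phi_n$ by a cutoff which vanishes outside $C_n$, equals $1$ on $C_n$ minus the layer, and has gradient at most $\Lambda_n^{-1/2}$. The resulting functions $\tilde\phi_n\in H^1(\R^d)$ satisfy
\[
\|\tilde\phi_n-\phi_n\|_{L^2(C_n)}\to0,\qquad A(\tilde\phi_n)=A(\phi_n)+o(1),\qquad T(\tilde\phi_n)\le e(m)+o(1).
\]
By Lemma \ref{stability}, along a subsequence $A(\phi_n)\to m$ and $\|\tilde\phi_n-\psi(\cdot-x_n)\|_s\to0$. Since $\psi>0$, the distance from $x_n$ to $\R^d\setminus C_n$ tends to infinity. Hence $\phi_n^2-\psi_{x_n}^2\to0$ in $L^1$ on unit balls of the torus, uniformly in the ball. The same is true of $e^{-\phi_n^2}-e^{-\psi_{x_n}^2}$. Finally,
\[
\int_\T\big|\omega_n-(1-e^{-\phi_n^2})\big|\,dx\le u-1+A(\phi_n)\to0 .
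\]
Thus $D_{\Lambda_n}(\phi_n^2,\omega_n)\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main C}]
Fix $\delta>0$, and choose $R>2$ with $\int_{|x|\ge R-2}\psi^2\,dx\le\delta$. The measure $\nu:=L_t+\one_{S_t}$ has mass at most $2$ under $\PP_t$. Let
\[
N_\Lambda:=\Lambda(\Z^d\setminus\{0\})+\overline{B_{2R}},\qquad\Lambda_0\ge\max\{4R,\Lambda(\delta)\}.
\]

{\it Step 1: choice of the torus.} We claim that for every $z\in\R^d$,
\begin{equation}\label{alias}
\big|\{\Lambda\in[\Lambda_0,2\Lambda_0]:z\in N_\Lambda\}\big|\le12dR .
\end{equation}
Indeed, if $z\in N_\Lambda$, then $\big||z_j|-k\Lambda\big|\le2R$ for some coordinate $j$ and some integer $k\ge1$. For given $j$ and $k$, this confines $\Lambda$ to an interval of length $4R/k$. It also forces $|z_j|/(3\Lambda_0)\le k\le2|z_j|/\Lambda_0$, and the sum of $1/k$ over this range is at most $1+\log6<3$. This proves \eqref{alias}.

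Take $\Lambda_0>96dR/\delta^2$. By \eqref{alias}, Fubini's theorem and Markov's inequality, more than half of the values $\Lambda\in[\Lambda_0,2\Lambda_0]$ satisfy
\begin{equation}\label{good}
(\nu\otimes\nu)\{(z,z'):z-z'\in N_\Lambda\}\le\delta^2 .
\end{equation}
By Lemma \ref{torus shape} and dominated convergence, the expected proportion of $\Lambda\in[\Lambda_0,2\Lambda_0]$ with $D_\Lambda(L_t^\Lambda,\one_{S_t^\Lambda})\ge\delta$ tends to zero. So, with $\PP_t$-probability $1-o(1)$, some $\Lambda$ satisfies both \eqref{good} and $D_\Lambda(L_t^\Lambda,\one_{S_t^\Lambda})<\delta$. Fix such a $\Lambda$.

{\it Step 2: lifting.} Let $x\in\R^d$ project to a point which realizes $D_\Lambda$. Put $w_k:=\nu(B_R(x+\Lambda k))$ for $k\in\Z^d$, and $w:=\sum_kw_k$. We choose the lift $x$ so that $w_0=\max_kw_k$. By \eqref{good},
\[
(w-w_0)^2\le w(w-w_0)\le w^2-\sum_kw_k^2\le\delta^2 .
\]
Thus the balls with $k\ne0$ carry in total at most $\delta$ of the mass of $\nu$.

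Let $\vp$ be a test function supported in the closure of an open unit ball $B$. We compare the integrals of $\vp$ against $L_t$ and $\one_{S_t}$ with its integrals against the two profiles centered at $x$. There are three cases.
\begin{itemize}
\item If $B\subset B_R(x)$, the integrals against $L_t$ and $\one_{S_t}$ differ by at most $\delta$ from those on the torus, and these are within $\delta$ of the integrals against the profiles.
\item If $B\subset B_R(x+\Lambda k)$ with $k\ne0$, all four integrals are at most $\delta$ in absolute value.
\item Otherwise $B$ misses all the balls $B_{R-2}(x+\Lambda k)$, so the profiles contribute at most $\delta$, both in $\R^d$ and on $\T$. As $|\vp|$ is a test function, its integrals against $L_t^\Lambda$ and $\one_{S_t^\Lambda}$ are at most $2\delta$. These dominate its integrals against $L_t$ and $\one_{S_t}$.
\end{itemize}
Hence each of the two norms in the theorem is at most $3\delta$.
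\end{proof}

\appendix

\section{Two estimates for the sausage on a torus}\label{app torus}

Here $\Lambda$ is fixed, $X$ denotes Brownian motion on $\T$, and $\rho$ and $\tau$ depend on $t\to\infty$ as above. Let $V_s\subset\T$ be the closed $\rho$-neighborhood of $X[0,s]$.

\begin{lemma}\label{local LLN}
For any initial law, $s>0$ and $F\in C(\T)$, we have $\tau\int_{V_s}F\,dx\to\int_0^sF(X_r)\,dr$ in $L^2$.
\end{lemma}

\begin{proof}
Let $\tilde V_s\subset\R^d$ be the sausage of the lifted path. By \eqref{LLN} and scaling, $\tau|\tilde V_s|\to s$ in $L^2$. This gives the necessary uniform integrability, so convergence in probability suffices. By the strong Markov property,
\[
\EE\big(|\tilde V_s|-|V_s|\big)\le\sum_{k\ne0}\EE\,|\tilde V_s\cap(\tilde V_s+\Lambda k)|
\le2\,\EE|\tilde V_s|\sum_{k\ne0}\PP\big(\beta[0,s]\cap\overline{B_{2\rho}(\Lambda k)}\ne\emptyset\big),
\]
where $\beta_0=0$. The last sum tends to zero, because points are polar and its terms have Gaussian decay in $k$. Hence $\tau|V_s|\to s$.

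Split $[0,s]$ into $j$ equal intervals, with sausages $V^1,\dots,V^j$. Then $\tau|V^i|\to s/j$, so $\tau(\sum_i|V^i|-|V_s|)\to0$. Thus $\tau\int_{V_s}F=\sum_i\tau\int_{V^i}F+o(1)$. This is a Riemann sum for $\int_0^sF(X_r)\,dr$, up to an error controlled by the oscillation of $F$ on the sets $V^i$. Let $t\to\infty$ and then $j\to\infty$.
\end{proof}

Put $\Phi(F):=1-F+F\log F$ for $0<F\le1$. For $\sigma\ge0$,
\begin{equation}\label{Legendre}
F\sigma+\Phi(F)\ge1-e^{-\sigma},\qquad\text{with equality if }F=e^{-\sigma}.
\end{equation}
Conditioning on a skeleton and using concentration, as we do next, is the idea of \cite{BBH1}. Combining it with \eqref{Legendre} lets us compare the sausage directly with the occupation measure.

\begin{lemma}\label{covering}
Let $\vp\in C(\T;[0,1])$ and $\delta,\Gamma>0$. There is a finite set $\cN\subset C(\T;(0,1])$ such that, for large $t$, with probability at least $1-e^{-\Gamma\tau}$,
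\begin{equation}\label{cover}
\int_{S_t^\Lambda}\vp\,dx\ge\min_{F\in\cN}\Big(\int\vp F\,dL_t^\Lambda+\int\vp\,\Phi(F)\,dx\Big)-\delta .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\delta<\frac12$, and it suffices to obtain $7\delta$ in place of $\delta$. Fix $\eps>0$ with $\delta^2/(4\eps)>\Gamma$, and let $n=\lfloor\tau/\eps\rfloor$. Let $\cG$ be generated by $X_0,X_\eps,\dots,X_{n\eps}$. For $1\le i\le n$ put $I_i=[(i-1+\delta)\eps,(i-\delta)\eps]$, and let $W_i$ be the closed $\rho$-neighborhood of $X(I_i)$.

Given $\cG$, the paths on the intervals $I_i$ are independent. Each has a density with respect to stationary Brownian motion on $\T$ which is bounded uniformly in $i$, $t$ and the skeleton. By Lemma \ref{local LLN}, for each $F\in C(\T)$,
\begin{equation}\label{conditional}
\EE\Big[\Big(\tau\int_{W_i}F\,dx-\int_{I_i}F(X_s)\,ds\Big)^2\,\Big|\,\cG\Big]\to0
\end{equation}
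uniformly in $i$ and the skeleton. In particular $\EE[|W_i|^2\mid\cG]\le2\eps^2/\tau^2$ for large $t$.

{\it Step 1: concentration.} Let $Z$ be the integral of $\vp$ over $\bigcup_iW_i\subset S_t^\Lambda$, and let $Z_i$ be the same integral with $W_i$ omitted from the union. Let $\cG_i$ be generated by $\cG$ and $W_1,\dots,W_i$. The increments of the martingale $\EE[Z\mid\cG_i]$ are $\Delta_i-\EE[\Delta_i\mid\cG_{i-1}]$, where $\Delta_i:=\EE[Z-Z_i\mid\cG_i]\in[0,|W_i|]$. Since $e^{-x}\le1-x+x^2/2$ for $x\ge0$, we have for $\lambda>0$
\[
\EE\big[e^{-\lambda(\Delta_i-\EE[\Delta_i\mid\cG_{i-1}])}\,\big|\,\cG_{i-1}\big]\le e^{\lambda^2\eps^2/\tau^2}.
\]
Chernoff's bound gives
\begin{equation}\label{concentration}
\PP\big(Z\le\EE[Z\mid\cG]-\delta\big)\le e^{-\delta^2\tau/(4\eps)}.
\end{equation}

{\it Step 2: the conditional mean.} Let $\ell_i(x):=\PP(x\in W_i\mid\cG)$ and $\ell:=\sum_i\ell_i$. By independence,
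\[
\EE[Z\mid\cG]=\int\vp\Big(1-\prod_i(1-\ell_i)\Big)dx\ge\int\vp\,(1-e^{-\ell})\,dx .
\]
Let $p_s$ be the heat kernel of $\T$ and $\eps'=(1-2\delta)\eps$. If the $i$-th bridge runs from $z$ to $z'$, translation invariance gives
\[
\ell_i(x)=\frac1{p_\eps(z'-z)}\,\EE_0\int_{V_{\eps'}}p_{\delta\eps}(x-v-z)\,p_{\delta\eps}(z'-x+v-X_{\eps'})\,dv ,
\]
where $\EE_0$ refers to Brownian motion started at $0$. Hence $\|\ell_i\|_{C^1}\le C/\tau$ and $\|\ell\|_{C^1}\le C$, with constants independent of $t$ and of the skeleton. By the Arzel\`a--Ascoli theorem there is a fixed finite family of continuous functions $\ell'\ge0$ such that $\ell$ is always within $L^1$-distance $\delta$ of one of them. Let $\cN$ consist of the functions $e^{-\ell'}$. For $F=e^{-\ell'}$ we have $F\ell+\Phi(F)=1-e^{-\ell'}+F(\ell-\ell')$. Therefore
\begin{equation}\label{mean}
\EE[Z\mid\cG]\ge\min_{F\in\cN}\int\vp\big(F\ell+\Phi(F)\big)\,dx-2\delta .
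\end{equation}

{\it Step 3: the occupation measure.} For $F\in\cN$ let $Y_F:=\tau^{-1}\sum_i\int_{I_i}(\vp F)(X_s)\,ds$. By \eqref{conditional}, $\int\vp F\ell\,dx=\EE[Y_F\mid\cG]+o(1)$, uniformly in the skeleton. Given $\cG$, $Y_F$ is a sum of $n$ independent variables with values in $[0,\eps/\tau]$. Hoeffding's inequality gives
\[
\PP\big(\EE[Y_F\mid\cG]\le Y_F-\delta\big)\le e^{-2\delta^2\tau/\eps}.
\]
Moreover $Y_F\ge\int\vp F\,dL_t^\Lambda-2\delta-\eps/\tau$. Together with \eqref{concentration} and \eqref{mean}, this proves \eqref{cover} with the error $6\delta+o(1)$, outside an event of probability at most $(1+\#\cN)e^{-\delta^2\tau/(4\eps)}$.
\end{proof}

\section{Uniqueness and nondegeneracy of the ground states}\label{app unique}

For $\mu>0$, results of this kind for positive radial solutions go back to Kwong \cite{K}, McLeod \cite{Mc} and Serrin and Tang \cite{ST}; see also Lewin and Rota Nodari \cite{LRN}. We borrow from these works the auxiliary function $sg'(s)-\lambda g(s)$, and our proof of nondegeneracy is the usual Sturm argument. For uniqueness we give a direct variational proof, which exchanges the cores of two ground states. It covers $d=2$, $\mu=0$ and nonmonotone $h$ at once.

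Fix $\mu\in J$. By (H1) and (H3), $s\mapsto h'(s^2)$ is positive on an interval $(0,s_0)$, $s_0\le\infty$, and negative beyond it. Hence $\{s>0:g(s)>0\}$ is an interval $(s_-,s_+)$. It contains $Q(0)$ for every ground state $Q$, because $g(Q(0))=-dQ''(0)\ge0$ and $Q$ is not constant.

\begin{lemma}\label{sign}
If $s_-<s_*<\min\{s_0,s_+\}$, there is $\lambda\in\R$ such that $k(s):=sg'(s)-\lambda g(s)$ is positive on $(0,s_*)$ and negative on $(s_*,s_+)$.
\end{lemma}

\begin{proof}
With $\sigma=s^2$ we have $k(s)/s=2\sigma h'(\sigma)-(\lambda-1)(h(\sigma)-\mu)$. For $s_-<s<\min\{s_0,s_+\}$ the function
\[
\frac{2\sigma h'}{h-\mu}=2\,\frac{\sigma h'}h\cdot\frac h{h-\mu}
\]
is positive and strictly decreasing, by (H3). Let $\lambda-1>0$ be its value at $s_*$. This gives the required signs on that interval. For $0<s\le s_-$ we have $h'>0$ and $h\le\mu$, so $k>0$. For $s_0\le s<s_+$ we have $h'\le0$ and $h>\mu$, so $k<0$.
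\end{proof}

\begin{theorem}\label{unique}
For each $\mu\in J$ there is only one ground state.
\end{theorem}

\begin{proof}
Suppose that $Q_1\ne Q_2$ are ground states. By ODE uniqueness we may assume $Q_1(0)>Q_2(0)$. By \eqref{identities} they have the same values $T^*$ of $T$ and $U^*=qT^*$ of $U_\mu$. For $0<s<Q_i(0)$ define $r_i(s)$ by $Q_i(r_i(s))=s$, and put $p_i(s):=-Q_i'(r_i(s))>0$. Let $\bar G_i(s)$ be the mean of $G(Q_i)$ over $B_{r_i(s)}$.

{\it Step 1: $\bar G_1-\bar G_2$ has no zero in $(0,Q_2(0))$.} Suppose that it vanishes at $s$. Let $\tilde Q_2$ be the dilate of $Q_2$ which takes the value $s$ at $r=r_1(s)$. Then $G(Q_1)$ and $G(\tilde Q_2)$ have the same integral over $B_r$. Let $\phi_1$ equal $\tilde Q_2$ in $B_r$ and $Q_1$ outside, and let $\phi_2$ equal $Q_1$ in $B_r$ and $\tilde Q_2$ outside. Then
\[
U_\mu(\phi_1)=U_\mu(Q_1),\qquad U_\mu(\phi_2)=U_\mu(\tilde Q_2),\qquad T(\phi_1)+T(\phi_2)=T(Q_1)+T(\tilde Q_2).
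\]
Since $Q_1$ and $\tilde Q_2$ are extremals, so is $\phi_1$. By Lemma \ref{extremals} it solves $-\Delta\phi_1=\lambda g(\phi_1)$ for some $\lambda$. As $\phi_1=Q_1$ outside $B_r$, we get $\lambda=1$ and then $\phi_1=Q_1$. This gives $Q_2(0)=Q_1(0)$, a contradiction.

{\it Step 2: the graphs meet at most once.} Suppose that $r_1(s)=r_2(s)=r$, and put
\[
\delta:=\int_{B_r}\big(G(Q_1)-G(Q_2)\big)\,dx\ne0,\qquad\gamma:=\int_{B_r}\big(|\nabla Q_1|^2-|\nabla Q_2|^2\big)\,dx .
\]
Integrating the identity $\big(r^d(Q'^2+G(Q))\big)'=r^{d-1}\big(d\,G(Q)-(d-2)Q'^2\big)$, we obtain
\[
|B_r|\,\big(p_1(s)^2-p_2(s)^2\big)=\delta-q\gamma .
\]
We claim that this has the sign of $\delta$. For $d=2$ there is nothing to prove. Let $d\ge3$ and, by symmetry, $\delta>0$. If $\delta\ge U^*$, then $q\gamma<qT^*\le\delta$. If $\delta<U^*$, apply \eqref{ineq3} to the function equal to $Q_2$ in $B_r$ and to $Q_1$ outside. It gives
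\[
1-\gamma/T^*\ge(1-\delta/U^*)^q>1-\delta/U^*,
\]
that is, $q\gamma<\delta$. This proves the claim. By Step 1, $\delta$ has the same sign at all meeting points. So all zeros of $Q_1-Q_2$ are simple and crossed in the same direction, and there is at most one.

{\it Step 3: the graphs do meet.} Otherwise $r_1>r_2$ on $(0,Q_2(0))$. The equation gives $(p_i^2)'=2(d-1)p_i/r_i-2g(s)$, so $(p_1^2-p_2^2)'<0$ wherever $p_1=p_2$. Since $p_1>p_2$ near $Q_2(0)$, it follows that $p_1>p_2$ on the whole interval. But $T(Q_i)=|\partial B_1|\int_0^{Q_i(0)}r_i^{d-1}p_i\,ds$, so $T(Q_1)>T(Q_2)$, a contradiction.

Thus there are $r_*$ and $s_*$ with $s_*<Q_2<Q_1$ for $r<r_*$ and $Q_1<Q_2<s_*$ for $r>r_*$. At the meeting point, $p_1>p_2$ and $\delta>0$.

{\it Step 4: $s_-<s_*<s_0$.} If $s_*\le s_-$, then $G$ is nonincreasing on $[0,s_*]$, and $G(Q_1)\ge G(Q_2)$ outside $B_{r_*}$. This gives $U_\mu(Q_1)-U_\mu(Q_2)\ge\delta>0$, which is false. Next, Green's formula gives
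\[
\int_{B_{r_*}}Q_1Q_2\big(h(Q_1^2)-h(Q_2^2)\big)\,dx=|\partial B_{r_*}|\,s_*\big(p_1(s_*)-p_2(s_*)\big)>0,
\]
which is impossible if $s_*\ge s_0$.

{\it Step 5: conclusion.} Take $\lambda$ and $k$ from Lemma \ref{sign}, and let
\[
\Xi(s):=\int_0^sk=sg(s)-\tfrac{1+\lambda}2G(s).
\]
This function increases strictly on $(0,s_*)$ and decreases strictly on $(s_*,s_+)$. Hence $\Xi(Q_1)<\Xi(Q_2)$ for all $r\ne r_*$. However, by \eqref{identities}, $\int\Xi(Q_i)\,dx=T^*-\frac{1+\lambda}2U^*$ for both values of $i$. This is a contradiction.
\end{proof}

\begin{theorem}\label{nondegenerate}
For $0<\mu<\bar m$ the operator $\cL$ has no nonzero radial element in its $L^2$-kernel.
\end{theorem}

\begin{proof}
The function $\partial_1Q$ lies in the kernel and changes sign. So the lowest eigenvalue of $\cL$ is negative, and its eigenfunction is radial. By \eqref{second order} there is no other negative eigenvalue. A radial element $\phi\ne0$ of the kernel is therefore the second radial eigenfunction. By Sturm's theorem it has exactly one zero $r_*>0$, and we may take $\phi>0$ for $r<r_*$. Let $s_*=Q(r_*)$. Green's formula and \eqref{L} give
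\begin{align*}
-2\int_{|x|>r_*}\phi\,g(Q)\,dx&=-|\partial B_{r_*}|\,y(r_*)\,\phi'(r_*)>0,\\
-2\int_{|x|<r_*}\phi\,Q^3h'(Q^2)\,dx&=|\partial B_{r_*}|\,s_*\,\phi'(r_*)<0 .
\end{align*}
The first identity forces $s_*>s_-$, and the second $s_*<s_0$. With $k$ from Lemma \ref{sign}, we then have $\phi\,k(Q)<0$ for $r\ne r_*$. But by \eqref{L}, $k(Q)$ is a linear combination of $\cL y$ and $\cL Q$, so $\langle\phi,k(Q)\rangle=0$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGK} H. Berestycki, T. Gallou\"et, O. Kavian, \emph{\'Equations de champs scalaires euclidiens non lin\'eaires dans le plan}, C. R. Acad. Sci. Paris S\'er. I Math. 297 (1983), 307--310.

\bibitem{BL} H. Berestycki, P.-L. Lions, \emph{Nonlinear scalar field equations, I. Existence of a ground state}, Arch. Rational Mech. Anal. 82 (1983), 313--345.

\bibitem{BBH1} M. van den Berg, E. Bolthausen, F. den Hollander, \emph{Moderate deviations for the volume of the Wiener sausage}, Ann. of Math. 153 (2001), 355--406.

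\bibitem{BBH2} M. van den Berg, E. Bolthausen, F. den Hollander, \emph{On the volume of the intersection of two Wiener sausages}, Ann. of Math. 159 (2004), 741--782.

\bibitem{Bo} E. Bolthausen, \emph{Localization of a two-dimensional random walk with an attractive path interaction}, Ann. Probab. 22 (1994), 875--918.

\bibitem{BrL} H. Brezis, E. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. 88 (1983), 486--490.

\bibitem{BZ} J. E. Brothers, W. P. Ziemer, \emph{Minimal rearrangements of Sobolev functions}, J. Reine Angew. Math. 384 (1988), 153--179.

\bibitem{BF} A. Burchard, A. Ferone, \emph{On the extremals of the P\'olya--Szeg\H o inequality}, Indiana Univ. Math. J. 64 (2015), 1447--1463.

\bibitem{DV1} M. D. Donsker, S. R. S. Varadhan, \emph{Asymptotic evaluation of certain Markov process expectations for large time, I}, Comm. Pure Appl. Math. 28 (1975), 1--47.

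\bibitem{DV2} M. D. Donsker, S. R. S. Varadhan, \emph{Asymptotics for the Wiener sausage}, Comm. Pure Appl. Math. 28 (1975), 525--565.

\bibitem{DST} S. Dovetta, E. Serra, P. Tilli, \emph{Action versus energy ground states in nonlinear Schr\"odinger equations}, Math. Ann. 385 (2023), 1545--1576.

\bibitem{EP} D. Erhard, J. Poisat, \emph{Uniqueness and tube property for the Swiss cheese large deviations}, arXiv preprint (2023).

\bibitem{K} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{LG} J.-F. Le Gall, \emph{Fluctuation results for the Wiener sausage}, Ann. Probab. 16 (1988), 991--1018.

\bibitem{LRN} M. Lewin, S. Rota Nodari, \emph{The double-power nonlinear Schr\"odinger equation and its generalizations: uniqueness, non-degeneracy and applications}, Calc. Var. Partial Differential Equations 59 (2020), Paper No. 197.

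\bibitem{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 2}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 223--283.

\bibitem{Mc} K. McLeod, \emph{Uniqueness of positive radial solutions of $\Delta u+f(u)=0$ in $\R^n$, II}, Trans. Amer. Math. Soc. 339 (1993), 495--505.

\bibitem{MZ} J. Mederski, X. Zeng, \emph{Normalized ground state solutions to the nonlinear Born--Infeld problem}, arXiv preprint (November 2026).

\bibitem{Ph} P. Phetpradap, \emph{Intersections of random walks}, PhD thesis, University of Bath, 2011.

\bibitem{Po} T. Povel, \emph{Confinement of Brownian motion among Poissonian obstacles in $\R^d$, $d\ge3$}, Probab. Theory Related Fields 114 (1999), 177--205.

\bibitem{ST} J. Serrin, M. Tang, \emph{Uniqueness of ground states for quasilinear elliptic equations}, Indiana Univ. Math. J. 49 (2000), 897--923.

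\bibitem{Sp} F. Spitzer, \emph{Electrostatic capacity, heat flow, and Brownian motion}, Z. Wahrsch. Verw. Gebiete 3 (1964), 110--121.

\bibitem{Sz} A.-S. Sznitman, \emph{On the confinement property of two-dimensional Brownian motion among Poissonian obstacles}, Comm. Pure Appl. Math. 44 (1991), 1137--1170.

\end{thebibliography}

\end{document}
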